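# The largest eigenvalue gaps of orthogonal and symplectic random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the largest bulk gaps of the Gaussian and circular orthogonal and symplectic ensembles, and of all real symmetric generalized Wigner matrices. The largest gap has Gumbel fluctuations around an explicit centering. For the Gaussian and circular ensembles with β = 1, 2, 4, we prove more generally that the largest spacings $\lambda_{i+r}-\lambda_i$ converge to a Poisson process, for every fixed $r$. The main tool is a multi-parameter form of Dieng's factorization of the eigenvalue generating function.

## 1. Introduction

### Previous results

Vinson [V] predicted that the largest gap of the circular unitary ensemble (CUE) has order $\sqrt{\log N}/N$. Ben Arous and Bourgade [BB] proved the first-order asymptotics for the CUE and the bulk of the GUE. Feng and Wei [FW] obtained the Gumbel fluctuations. These results were extended to complex Hermitian generalized Wigner matrices by Bourgade [B] and by Landon, Lopatto and Marcinek [LLM]. In 2026 Charlier [C] extended them to general unitary-invariant ensembles.

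All of this work concerns consecutive eigenvalues at β = 2, and rests on the negative correlation of holes in determinantal processes. To my knowledge, the other symmetry classes have remained open even to first order.

- [LLM] pose the problem of finding the normalized limit of the largest GOE gap. Both [LLM] and [B] point out that a GOE result is the missing input for real Wigner matrices.
- [FW] note that even the order of the largest gap $M_N$ is unknown for the COE and CSE. For the circular β-ensemble they conjecture that $NM_N/\sqrt{(64/\beta)\log N}\to1$ in every $L^p$, and they expect Gumbel fluctuations.

We solve the first problem, including the fluctuations, and prove both predictions of [FW] for β = 1 and 4. We do not treat other values of β.

### Setting

Let β ∈ {1, 2, 4}, and let $\lambda_1<\dots<\lambda_N$ follow one of two laws.

**Gaussian.** The density is proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i e^{-\beta N\lambda_i^2/4}$. Put $\sigma(y)=\sqrt{4-y^2}$ and fix $I=[y_-,y_+]\subset(-2,2)$ with $y_-<y_+$. We set $\lambda_i=+\infty$ for $i>N$. By the semicircle law, this convention does not affect the results.

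**Circular.** The density on $[-\pi,\pi)^N$ is proportional to $\prod_{j<k}|e^{i\lambda_j}-e^{i\lambda_k}|^\beta$, and $\lambda_{j+N}=\lambda_j+2\pi$. Put $\sigma\equiv1$, and let $I$ be an arc of positive length or the whole circle.

Let $E_\beta(m;u)$ be the $N\to\infty$ limit of the probability that an arc of length $4u/N$ contains exactly $m$ points of the circular ensemble. We use the following known asymptotics. For fixed $m$, as $u\to\infty$,

$$
E_\beta(m;u)\sim\kappa_{\beta,m}\,u^{\gamma_m}\,e^{-\beta u^2/4+b_mu},\tag{1}
$$

where

$$
b_m=\beta m+\frac\beta2-1,\qquad
\gamma_m=\frac14\Big(\frac\beta2+\frac2\beta-3\Big)-\frac{\beta m^2}4-\Big(\frac\beta2-1\Big)\frac m2 .
$$

With $\alpha_m=m!/(4\sqrt\pi\,8^m)$ and $c_0=e^{3\zeta'(-1)/2}$, the constants are

$$
\kappa_{1,0}=2^{7/24}c_0,\qquad \kappa_{1,1}=2^{-5/24}c_0,\qquad \kappa_{1,m+2}=\alpha_m\kappa_{1,m},
$$

$$
\kappa_{2,0}=2^{1/12}c_0^2,\qquad \kappa_{2,m+1}=\alpha_m\kappa_{2,m},\qquad \kappa_{4,m}=2^{-m^2-m/2-9/8}\kappa_{1,2m+1}.
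$$

Formula (1) combines two results. First, Ehrhardt [E] proved that the even and odd sine-kernel determinants satisfy
$$D_\pm\sim 2^{1/24\pm1/4}c_0\,u^{-1/8}e^{-u^2/4\mp u/2}.$$
Classically, $E_1(0;u)=D_+$, $E_1(1;u)=D_--D_+$ and $E_2(0;u)=D_+D_-$ [M]. Second, Basor, Tracy and Widom [BTW] found the ratios for fixed $m$ from the sine-kernel eigenvalue asymptotics of Fuchs [F] and Slepian. In our units they read

$$
\frac{E_2(m+1;u)}{E_2(m;u)}\sim\frac{E_1(m+2;u)}{E_1(m;u)}\sim\frac{\alpha_m e^{2u}}{u^{m+1/2}},\qquad E_4(m;u)\sim\tfrac12E_1(2m+1;2u).
$$

### New results

Fix $r\ge1$. Write $b=b_{r-1}$, $\kappa=\kappa_{\beta,r-1}$, $\sigma_*=\min_I\sigma$ and $\ell=2\sqrt{\log N/\beta}$. Define $A$ and $q$ as follows.

- In the circular case, $A=\beta|I|/8$ and $q=\gamma_{r-1}+1$.
- In the Gaussian case, $A=e_I\sigma_*^3/(4y_*)$ and $q=\gamma_{r-1}-1$. Here $y_*=\max|y_\pm|$, and $e_I=2$ if $y_-=-y_+$, while $e_I=1$ otherwise.

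Set

$$
u_r(x)=\ell+\frac{2b}\beta+\frac2{\beta\ell}\Big(x+q\log\ell+\log(A\kappa)+\frac{b^2}\beta\Big),\qquad t_r(x)=\frac{4u_r(x)}{N\sigma_*}.\tag{2}
$$

**Theorem 1.** *Define $\tau_i$ by $\lambda_{i+r}-\lambda_i=t_r(\tau_i)$. For each of the six ensembles and each $r\ge1$, the points $\{\tau_i:\lambda_i\in I\}$ converge to the Poisson process of intensity $e^{-x}dx$, in the sense that their counts above any finitely many levels converge jointly in law. In particular, the $k$-th largest point $\tau_{(k)}$ satisfies*

$$
\mathbb P(\tau_{(k)}\le x)\longrightarrow e^{-e^{-x}}\sum_{j<k}\frac{e^{-jx}}{j!}.\tag{3}
$$

The case β = 2, $r=1$ recovers [FW], with the same constants. All other cases are new. The shift $2b/\beta$ in (2) vanishes only in that known case.

**Corollary 2.** *For the COE and CSE, $NM_N/\sqrt{(64/\beta)\log N}\to1$ in $L^p$ for every $0<p<\infty$.*

Following [LLM], a real symmetric *generalized Wigner matrix* has independent centered entries $H_{ij}$, $i\le j$. Their variances are comparable to $1/N$ and sum to 1 in each row, and each moment of $\sqrt N H_{ij}$ is uniformly bounded. Discrete entries are allowed.

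**Corollary 3.** *For such a matrix, let $T_k$ be the $k$-th largest gap $\lambda_{i+1}-\lambda_i$ with $\lambda_i\in I$. Then*

$$
\frac{\sqrt{\log N}}4\Big(N\sigma_*T_k-8\sqrt{\log N}+4\Big)+\frac9{16}\log\log N-c_I
$$

*has the limit law (3), where*

$$
c_I=\log\frac{e_I\sigma_*^3}{4y_*}-\frac56\log2+\frac32\zeta'(-1)+\frac14 .
$$

### Method

Dieng [D], extending Tracy and Widom [TW], studied the generating function $\mathbb E(1-s)^{\#J}$, where $\#J$ counts the eigenvalues in $J$. He showed that for the GOE its square is a GUE determinant with parameter $2s-s^2$, times a determinant of bounded size. He used this at the spectral edge.

We use the same reduction in the bulk, with one parameter for each of several intervals of length about $\sqrt{\log N}$ mean spacings. An uncertainty principle bounds the small determinant by $N^{o(1)}$. So negative correlation holds up to a factor $N^{o(1)}$, and polynomially small errors in the kernel give small *relative* errors in very small probabilities.

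Two further ideas come from [BB, FW]: comparing scalar determinants, and counting gaps by integrating hole probabilities.

## 2. The generating function

Put $\nu=1$ for β = 1, 2 and $\nu=2$ for β = 4, and let $n=\nu N$. We define a coordinate $x$ and a space $V_n$.

- In the circular case, $x=\lambda\in(-\pi,\pi)$. The space $V_n$ is spanned by $e^{imx}$ for $m=-\frac{n-1}2,\dots,\frac{n-1}2$.
- In the Gaussian case, $x=\lambda\sqrt{n/2}\in\mathbb R$. The space $V_n$ is spanned by the orthonormal Hermite functions $h_0,\dots,h_{n-1}$.

Let $K_n$ be the kernel of the orthogonal projection onto $V_n$, and let $(v_j)$ be a basis of $V_n$. For β = 2 the points are determinantal with kernel $K_n$. The density of the ordered points is proportional to $\det[v_j(x_i)]$ for β = 1, and to $\det[v_j(x_i),v_j'(x_i)]$ for β = 4 [M].

Let $\varepsilon(x)=\frac12\operatorname{sgn}x$, and write $\varepsilon v=\int\varepsilon(\cdot-y)v(y)\,dy$. Let $\bar v$ be the average of the limits of $v$ at the two ends of the domain, so that $v=\varepsilon v'+\bar v$. The bilinear form

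$$\omega(v,w)=\int vw'-\bar w\int v'$$

is antisymmetric. For β = 1, let $W=\varepsilon V_n$ if $N$ is even, and $W=\varepsilon V_n\oplus\mathbb C1$ if $N$ is odd. For β = 4, let $W=V_n$.

Let $J$ be the union of disjoint compact intervals $J_1<\dots<J_k$, and put

$$\Phi(z)=\mathbb E\prod_i z_i^{\#J_i}.$$

Let $f=z_i$ on $J_i$ and $f=1$ elsewhere. Let $d_a=f(a+)-f(a-)$ for $a\in\partial J$. Put $g=1-f^2$ if β = 1, and $g=1-f$ otherwise. (For β = 1 and $z_i=1-s$, this is Dieng's $2s-s^2$.)

For β = 1, 4, define an antisymmetric form on the Sobolev space $H^1(J)=\bigoplus_i H^1(J_i)$ by

$$
R(v,w)=-\frac12\int_Jg\,(vw'-v'w)-\mathbf 1_{\beta=1}\sum_{a,a'\in\partial J}d_ad_{a'}\,\varepsilon(a-a')\,v(a)w(a').\tag{4}
$$

Integration by parts gives

$$R(v,w)=-\int_Jgvw'+\sum_{a,a'} v(a)\Gamma_{aa'}w(a'),$$

where the $2k\times2k$ matrix Γ is bounded when all $|z_i|\le1$.

Let $G$ be any kernel that is smooth on each $J_i\times J_j$. Write $S=\partial_xG$ and $(GRw)(x)=R(G(x,\cdot),w)$. Define

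$$
\mathcal D(G)=\begin{cases}\det(1+GR)_{H^1(J)},&\beta=1,4,\\ \det(1-Sg)_{L^2(J)},&\beta=2.\end{cases}
$$

These operators are trace class by smoothness, and $\mathcal D(G)$ is entire in $z$. It is invariant under smooth increasing changes of coordinate, with $G$ transformed as a scalar. From here through Section 4, put $p=2$ for β = 1, 4 and $p=1$ for β = 2.

**Lemma 4.** *We have $\Phi^p=\mathcal D(G_N)$, where $G_N(x,y)=\int_y^xS_N(t,y)\,dt$. For β = 2, $S_N=K_n$. For β = 1, 4, the kernel $G_N$ is characterized by*

$$
G_N(\cdot,y)\in W,\qquad \omega(v,G_N(\cdot,y))=v(y)\quad\text{for all }v\in W.\tag{5}
$$

*Proof.* The case β = 2 is standard. Otherwise we use de Bruijn's formulas [dB].

For β = 4, they show that Φ is proportional to the Pfaffian on $W$ of
$$\tfrac12\int f(vw'-v'w)=(\omega+R)(v,w).$$

For β = 1, they show that Φ is proportional to the Pfaffian of $\int\varepsilon(fv')\,fw'$ on $\varepsilon V_n$, bordered by $\int fw'$ if $N$ is odd. For $v\in\varepsilon V_n$ we have

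$$\varepsilon(fv')=fv-\sum_ad_av(a)\,\varepsilon(\cdot-a).$$

This also holds at the jumps, if $f$ is given its mean value there. Applying it first to $v$ and then to $w$ gives

$$
\int\varepsilon(fv')fw'=\int f^2vw'+\sum_ad_av(a)\,\varepsilon(fw')(a)=(\omega+R)(v,w).
$$

Let $\Delta_iw$ be the increment of $w$ across $J_i$. By (4),

$$R(1,w)=-\sum_i\tfrac12\big[(1-z_i^2)+(1-z_i)^2\big]\Delta_iw=-\sum_i(1-z_i)\Delta_iw.\tag{6}$$

So the border is $(\omega+R)(1,w)$.

In every case, therefore, $\Phi^2=\det(\Omega+R)/\det\Omega$, where Ω and $R$ are the matrices of the two forms in a basis $(w_j)$ of $W$. The matrix Ω is invertible because the normalizing constant is nonzero. Put

$$G_N(x,y)=\sum_{i,j}w_i(x)(\Omega^{-1})_{ij}w_j(y).$$

This is the unique solution of (5), and it vanishes on the diagonal. Finally, $\det(1+\Omega^{-1}R)=\det(1+G_NR)$. ∎

**Lemma 5 (reduction to a scalar kernel).** *For β = 1, 4, if $1-Sg$ is invertible on $L^2(J)$, then*

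$$
\mathcal D(G)=\det(1-Sg)\,\det(1+M\Gamma),\tag{7}
$$

*where, for $a,a'\in\partial J$,*

$$
M_{aa'}=G(a,a')+\int_JG(a,y)\,g(y)\,\big[(1-Sg)^{-1}S(\cdot,a')\big](y)\,dy .
$$

*Proof.* The operator $GR$ factors through the map $w\mapsto(w',w|_{\partial J})\in L^2(J)\oplus\mathbb C^{2k}$. Exchanging the two factors gives

$$
\mathcal D(G)=\det\begin{pmatrix}1-Sg&S(\cdot,\partial J)\,\Gamma\\-G(\partial J,\cdot)\,g&1+G(\partial J,\partial J)\,\Gamma\end{pmatrix}.
$$

Now take the Schur complement. ∎

The kernel $G_N$ does not decay at large distances: it approaches $\pm\frac12$. The next lemma shows that this long-range part cancels exactly.

**Lemma 6.** *Let $G_0$ be antisymmetric and vanish on $J_i\times J_j$ for $i\ne j$. Let $\mathcal E=\varepsilon(i-j)$ on $J_i\times J_j$. Then $\mathcal D(G_0+\mathcal E)$ is the product of the $k$ single-interval determinants $\mathcal D(G_0|_{J_i\times J_i})$.*

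*Proof.* This is immediate for β = 2. Otherwise, let $R_0$ be (4) without the terms that couple different intervals. Put $T=G_0R_0$ and $Q=\mathcal ER_0$. The required product is $\det(1+T)$. With $1_i$ the indicator of $J_i$,

$$Qw=\sum_{i,j}1_i\,\varepsilon(i-j)\,R_0(1_j,w).$$

*The case β = 1.* As in (6), $R_0(1_j,w)=-(1-z_j)\Delta_jw$. Hence $Q^2=0$. The terms omitted from $R_0$ sum to

$$-\sum_{i,j}\varepsilon(i-j)(1-z_i)(1-z_j)\,\Delta_iv\,\Delta_jw=R_0(v,Qw).$$

It follows that
$$1+(G_0+\mathcal E)R=1+(T+Q)(1+Q)=(1+T)(1+Q),$$
and $\det(1+Q)=1$.

*The case β = 4.* Here $R=R_0$. By analyticity we may take $z$ near $(1,\dots,1)$, so that $1+T$ is invertible. By the finite-rank determinant formula, it suffices to show that $R_0(1_i,w)=0$ for $w=(1+T)^{-1}1_j$ and all $i,j$.

For $i\ne j$ this holds because $w$ is supported on $J_j$. For $i=j$,
$$R_0(1_j,w)=R_0(w,w)+R_0(Tw,w).$$
The first term vanishes by antisymmetry. The second is the functional $R_0(\cdot,w)$ applied to both variables of the antisymmetric kernel $G_0$, so it also vanishes. ∎

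## 3. A uniform kernel estimate

Introduce the *unfolded coordinate* $\xi(\lambda)=\frac N4\int_0^\lambda\sigma$, and the kernels

$$
K(\xi,\eta)=\frac{\sin2\nu(\xi-\eta)}{\pi(\xi-\eta)},\qquad G_\infty(\xi,\eta)=\int_\eta^\xi K(t,\eta)\,dt .
$$

The kernel $G_\infty$ is bounded and antisymmetric, and equals $\varepsilon(\xi-\eta)+O(|\xi-\eta|^{-1})$. Fix a compact interval $I'$ in $(-2,2)$ (Gaussian case) or in $(-\pi,\pi)$ (circular case).

**Lemma 7.** *In the unfolded coordinate, uniformly on $\xi(I')^2$,*

$$|S_N-K|+|G_N-G_\infty|=O(N^{-1/3}).$$

*Proof.* We compute in the coordinate $x$. Unfolding multiplies $S_N$ by $dx/d\xi$.

**Circular case.** We claim that
$$S_N=K_n=\frac{\sin(n(x-y)/2)}{2\pi\sin((x-y)/2)}.$$
Indeed, $G=\int_y^xK_n(t,y)\,dt$ lies in $W$ and satisfies (5) for $v\in V_n$. For even $n$ we have $W=V_n$, so this suffices. For odd $n$ it remains to test $v(x)=x$, and then $\omega(v,G)=-\int G\,dx=y$.

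With $s=x-y$, the difference $K_n-\sin(ns/2)/(\pi s)$ is $\sin(ns/2)$ times a fixed smooth function on $(-2\pi,2\pi)$. It is $O(1)$, and its integral is $O(1/n)$. The lemma follows with error $O(1/N)$.

**Gaussian case: the kernel.** Put $c_j=\int h_j$, which is nonzero exactly when $j$ is even. The recurrence $h_j'=\sqrt{j/2}\,h_{j-1}-\sqrt{(j+1)/2}\,h_{j+1}$ gives

$$K_nv'-(K_nv)'=\sqrt{n/2}\,\big(\langle v,h_n\rangle h_{n-1}+\langle v,h_{n-1}\rangle h_n\big).$$

So, whenever $v'\in V_n$,

$$
v=K_nv+\bar v+\sqrt{n/2}\,\big(\langle v,h_n\rangle\,\varepsilon h_{n-1}+\langle v,h_{n-1}\rangle\,\varepsilon h_n\big).\tag{8}
$$

Taking $v=1$ and $n$ even gives

$$K_n1+\sqrt{n/2}\;c_n\,\varepsilon h_{n-1}=0.\tag{9}$$

We now check that (5) leads to the classical kernels [M]:

$$
S_N(x,y)-K_n(x,y)=\begin{cases}
\sqrt{n/2}\,h_{n-1}(x)\,\varepsilon h_n(y),&\beta=1,\ n\text{ even},\\
h_{n-1}(x)\big(\sqrt{n/2}\,\varepsilon h_n(y)+1/c_{n-1}\big),&\beta=1,\ n\text{ odd},\\
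\sqrt{n/2}\,h_n(x)\,\varepsilon h_{n-1}(y),&\beta=4.
\end{cases}\tag{10}
$$

- In the first case, $W=V_{n-1}+\mathbb C\,\varepsilon h_{n-2}$ is orthogonal to $h_n$. By (8), $\varepsilon S_N(\cdot,y)$ solves (5).
- In the second case, $W=V_{n-1}+\mathbb C1+\mathbb C\,\varepsilon h_{n-1}$. On this space $\bar v=\langle v,h_{n-1}\rangle/c_{n-1}$, and $\langle v,h_n\rangle$ is a multiple of $\int v'$. So (8) reads $v(y)=\int vS_N(\cdot,y)+c(y)\int v'$ for some function $c$. Then $\varepsilon S_N(\cdot,y)-c(y)$ solves (5).
- In the third case, $S_N(\cdot,y)\in V_{n+1}$ has integral zero by (9). Hence $\varepsilon S_N(\cdot,y)\in V_n$, and it solves (5).

**Gaussian case: the estimates.** Let $\varpi(x)=\sqrt{2n-x^2}$, so that $\varpi\,dx=2\nu\,d\xi$. We use two standard estimates, uniform for $|x|\le c\sqrt{2n}$ with $c<1$ and for $|j-n|\le2$ (see [S, Theorem 8.22.9] and [C, Lemma 2.1]):

$$h_j(x)=O(n^{-1/4}),\qquad K_n(x,x)=\varpi(x)/\pi+O(n^{-1/2}).$$

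For $j=n-1,n$, the recurrence gives $h_j'=O(n^{1/4})$. Integrating $h_j=-h_j''/(2j+1-x^2)$ by parts then gives $\int_0^xh_j=O(n^{-3/4})$.

We also have $c_{2j}=\sqrt{2\pi}\,|h_{2j}(0)|\asymp j^{-1/4}$ and

$$K_n1(0)=\sqrt2\sum_{2j<n}(-1)^j\binom{2j}j4^{-j}=O(1).$$

So (9) gives $\varepsilon h_j(0)=O(j^{-1/4})$ for odd $j$. For even $j$, $\varepsilon h_j(0)=0$. Hence the right side of (10) is $O(1)$, and its $x$-integrals in the bulk are $O(n^{-1/2})$. After unfolding, it contributes $O(n^{-1/2})$ to both $S_N$ and $G_N$.

It remains to treat $K_n$. Fix $y$ and put

$$F(x)=(x-y)K_n(x,y)=\sqrt{n/2}\,\big(h_n(x)h_{n-1}(y)-h_{n-1}(x)h_n(y)\big).$$

Then $F=O(1)$, and $F$ has a primitive that is $O(n^{-1/2})$. With $\Lambda=\sqrt n\,|x-y|$, the Hermite equation gives $F''+\varpi(y)^2F=O(1+\Lambda)$. Since $F(y)=0$ and $F'(y)=K_n(y,y)$, variation of constants yields

$$K_n(x,y)=\frac{\sin(\varpi(y)(x-y))}{\pi(x-y)}+O\big((1+\Lambda)n^{-1/2}\big).$$

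Between $x$ and $y$ we have $\varpi/\varpi(y)=1+O(\Lambda/n)$. So for $\Lambda\le n^{1/3}$, the unfolded kernel differs from $K$ by $O(n^{-2/3})$, and the integral of this difference is $O(n^{-1/3})$.

For $\Lambda\ge n^{1/3}$, both unfolded kernels are $O(n^{-1/3})$. So are their integrals over any interval in this range, by one integration by parts. ∎

## 4. Decoupling of nearly empty intervals

Write $L=\sqrt{\log N}$. Note that $e^{CL}=N^{o(1)}$ for every constant $C$.

**Proposition 8.** *Fix $k$ and $B\geq1$. Let $J_1,\dots,J_k\subset\xi(I')$ be disjoint compact intervals with unfolded lengths $u_i\in[L/B,BL]$, and let $0\le m_i\le B$ be integers. The following estimates hold uniformly.*

*(a) With no separation assumption,*
$$\mathbb P(\#J_i=m_i\text{ for all }i)\le\exp\Big(CL-\frac\beta4\sum_iu_i^2\Big).$$

*(b) If the mutual distances of the intervals are at least $N^{1/3}$, then*
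$$\mathbb P(\#J_i=m_i\text{ for all }i)=\big(1+O(N^{-1/4})\big)\prod_iE_\beta(m_i;u_i).$$

*Proof.* Constants $C$ may change from line to line.

**Step 1: the sine kernel.** Nazarov's uncertainty principle [N] states that if $v\in L^2(\mathbb R)$ has Fourier transform supported in a set Σ of finite measure, then

$$\|v\|^2\le Ce^{C|J||\Sigma|}\int_{\mathbb R\setminus J}|v|^2.$$

The operator $K$ is the projection onto the frequencies in $[-2\nu,2\nu]$. Its restriction $K_J$ to $J$ therefore satisfies $\|(1-K_J)^{-1}\|\le e^{CL}$, wherever the intervals lie. The same bound holds for $K_0=\bigoplus_iK_{J_i}$.

By Fischer's inequality for positive operators and (1),

$$
\det(1-K_J)\le\Pi:=\det(1-K_0)=\prod_iE_2(0;\nu u_i),\qquad \Pi^{1/p}=e^{-\frac\beta4\sum u_i^2+O(L)}.\tag{11}
$$

**Step 2: stability.** Let $G_0$ be the block-diagonal part of $G_\infty$ on $J\times J$. Let $(G_*,S_*)$ be either $(G_\infty,K_J)$ or $(G_0+\mathcal E,K_0)$. Suppose that on $J\times J$,
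$$|G_N-G_*|+|S_N-S_*|\le\delta:=CN^{-1/3}.$$
We claim that if $C_1$ is large and $\max|z_i|\le\rho:=e^{-C_1L}$, then

$$
|\mathcal D(G_*)|\le e^{CL}\Pi,\qquad|\mathcal D(G_N)-\mathcal D(G_*)|\le\delta e^{CL}\Pi.\tag{12}
$$

We have $|g-1|\le\rho$ on $J$, and $S_*$ has trace norm $O(L)$. Step 1 therefore gives $|\det(1-S_*g)|\le2\Pi$ for large $C_1$. Since $\|S_N-S_*\|_{HS}\le\delta|J|$, a Neumann series shows that both $(1-S_*g)^{-1}$ and $(1-S_Ng)^{-1}$ have norm at most $e^{CL}$.

Put $U=(S_N-S_*)g$. Then $\det(1-S_Ng)=\det(1-S_*g)\det(1-U')$, where

$$U'=U+(1-S_*g)^{-1}S_*g\,U.$$

The trace of $U$ is the integral of its kernel over the diagonal, so it is $O(\delta L)$. The second term contains a product of two Hilbert–Schmidt operators. Hence $|\operatorname{tr}U'|+\|U'\|_{HS}\le\delta e^{CL}$, and so $\det(1-U')=1+O(\delta e^{CL})$. This proves (12) for β = 2.

For β = 1, 4, use (7). The entries of $M$ are at most $e^{CL}$ for both kernels. By the resolvent identity they differ by at most $\delta e^{CL}$. Since $M$ has the fixed size $2k$, (12) follows.

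**Step 3: proof of (a).** Take $G_*=G_\infty$. Lemmas 4 and 7 and (12) give $|\Phi|\le e^{CL}\Pi^{1/p}$ on the polydisc of radius ρ. Extracting a coefficient by Cauchy's estimate costs a factor $\rho^{-\sum m_i}\le e^{CL}$. Now apply (11).

**Step 4: proof of (b).** Put $\phi(z;u)=\sum_mE_\beta(m;u)z^m$. On a single interval of length $u$,
$$\mathcal D(G_\infty)=\phi(z;u)^p\qquad(|z|<1).$$
To see this, fix $u$ and let $N\to\infty$ in Lemma 4 for the circular ensemble. Step 2, with $L$ replaced by a constant, gives the identity near $z=0$. It extends by analyticity.

Under the separation assumption, Step 2 applies with $G_*=G_0+\mathcal E$. By Lemma 6,

$$\Big|\Phi(z)^p-\prod_i\phi(z_i;u_i)^p\Big|\le\delta e^{CL}\Pi.\tag{13}$$

By (1) and the case $k=1$ of (12), we have $|\phi(z;u_i)|\le e^{CL}\phi(0;u_i)$ for $|z|\le\rho$. The Schwarz lemma then gives
$$|\phi(z;u_i)/\phi(0;u_i)-1|\le\tfrac12$$
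on a smaller disc, of radius $\rho'=e^{-C_2L}$.

On the polydisc of radius $\rho'$, put $\Psi=\Phi/\prod_i\phi(z_i;u_i)$. By (1), (11) and (13), $\Psi^p=1+O(\delta e^{CL})$. Since Ψ is continuous and $\Psi(0)\ge0$, it follows that $\Psi=1+O(\delta e^{CL})$.

By Cauchy's estimate, the probability in (b) differs from $\prod_i E_\beta(m_i;u_i)$ by at most $\delta e^{CL}\prod_i E_\beta(0;u_i)$. Finally, (1) shows that $E_\beta(0;u_i)\le E_\beta(m_i;u_i)$ for large $N$. ∎

## 5. Proof of Theorem 1

We return to the coordinate λ. In the circular case, assume for now that $I$ has length less than $2\pi$, and rotate it to an interval $[y_-,y_+]\subset(-\pi,\pi)$. In both cases we may then use the convention $\lambda_i=+\infty$ for $i>N$ and $\lambda_i=-\infty$ for $i\le0$. Choose $I'$ to contain a neighborhood of $I$.

Call an index $i$ *$x$-large* if $\lambda_i\in I$ and $\lambda_{i+r}-\lambda_i>t_r(x)$. Let $X_r(x)$ be the number of such indices. Abbreviate $t=t_r(x)$ and $u=u_r(x)$, and put $d=N^{-1/2}$.

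### Step 1: the intensity

Define

$$
\hat u(y)=\frac{u\,\sigma(y)}{\sigma_*},\qquad\theta(y)=\frac{\beta N\sigma(y)\hat u(y)}8,\qquad\mu_x(y)=\theta(y)\,E_\beta(r-1;\hat u(y)).
$$

The unfolded length of $[y,y+t]$ is $\hat u(y)+O(L^2/N)$. Since $\beta u^2/4=\log N+O(L)$, we have $\mu_x\le e^{CL}$ within distance $1/N$ of $I$. We claim that

$$
\int_I\mu_x\sim A\kappa N\,u^qe^{-\beta u^2/4+bu}\longrightarrow e^{-x}.\tag{14}
$$

In the circular case the first relation is just (1). In the Gaussian case, (1) gives

$$
\frac{\mu_x(y)}{\mu_x(y_*)}=(1+o(1))\exp\Big(-\Big(\frac{\beta u^2}{4\sigma_*^2}+O(u)\Big)(y_*^2-y^2)\Big)
$$

uniformly on $I$. The integral of this ratio is asymptotic to $2e_I\sigma_*^2/(\beta u^2y_*)$, which gives the first relation. The limit in (14) follows from (2) by completing the square.

### Step 2: separated tuples

Let $Y(x_1,\dots,x_k)$ count the tuples $(i_1,\dots,i_k)$ in which $i_j$ is $x_j$-large and the points $\lambda_{i_j}$ are pairwise more than $d$ apart. We show that

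$$\mathbb E\,Y(x_1,\dots,x_k)\longrightarrow e^{-x_1-\dots-x_k}.\tag{15}$$

Fix a small $\eta>0$ and put $h=\eta/(NL)$. Let $s^-=t$ and $s^+=t-h$, and let $I^-=[y_-+h,y_+]$ and $I^+=[y_-,y_++h]$. Define

$$\chi_i^\pm(y)=\mathbf 1\{y-h\le\lambda_i<y,\ \lambda_{i+r}>y+s^\pm\}.$$

Directly from the definitions,

$$
\frac1h\int_{I^-}\chi_i^-\ \le\ \mathbf 1\{i\text{ is }x\text{-large}\}\ \le\ \frac1h\int_{I^+}\chi_i^+ .
$$

Exactly $(r-\#[a,a'])_+$ indices satisfy $\lambda_i<a$ and $\lambda_{i+r}>a'$. Therefore

$$
w_x^\pm(y):=\sum_i\chi_i^\pm(y)=\big(r-\#[y,y+s^\pm]\big)_+-\big(r-\#[y-h,y+s^\pm]\big)_+ .\tag{16}
$$

Let $\mathcal U^-\subset(I^-)^k$ be the set where all mutual distances exceed $2d$. Let $\mathcal U^+\subset(I^+)^k$ be the set where they exceed $d/2$. Then

$$
h^{-k}\int_{\mathcal U^-}\prod_jw_{x_j}^-(y_j)\,dy\ \le\ Y\ \le\ h^{-k}\int_{\mathcal U^+}\prod_jw_{x_j}^+(y_j)\,dy.
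$$

Expand each product using (16), and apply Proposition 8(b) to each of the boundedly many terms. By (1),
$$\sum_{m<r}(r-m)E_\beta(m;\cdot)\sim E_\beta(r-1;\cdot).$$
Also by (1), lengthening the interval by $h$ multiplies this quantity by $e^{-\theta(y)h}+o(1)$. Since $\theta(y)h\asymp\eta$, we obtain, uniformly on $\mathcal U^\pm$,

$$h^{-k}\,\mathbb E\prod_jw_{x_j}^\pm(y_j)=(1+O(\eta)+o(1))\prod_j\mu_{x_j}(y_j).$$

Replacing $\mathcal U^\pm$ by $I^k$ changes the integral of $\prod_j\mu_{x_j}$ by $O(de^{CL})=o(1)$. Use (14), let $N\to\infty$, and then let $\eta\to0$. This proves (15). In particular,

$$\mathbb E X_r(x)\to e^{-x}\qquad\text{for every }r\text{ and }x.\tag{17}$$

### Step 3: nearby disjoint spacings

Write $X=X_r(x)$. For each $x$-large $i$, let $y$ be the first point of $N^{-1}\mathbb Z$ strictly to the right of $\lambda_i$. The interval $[y,y+t-1/N]$ lies in $(\lambda_i,\lambda_{i+r})$. It contains fewer than $r$ points and has unfolded length at least $u-O(1)$.

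Each grid point arises from at most $r$ indices. Indices with $|i-j|\ge r$ give disjoint intervals. By Proposition 8(a), any $k$ given disjoint intervals of this form all contain fewer than $r$ points with probability at most $N^{-k}e^{CL}$.

Let $Z_k$ count the $k$-tuples of $x$-large indices with pairwise $|i-j|\ge r$. Let $\mathcal B_1$ be the event that two $x$-large indices satisfy $|i-j|\ge r$ and $|\lambda_i-\lambda_j|\le d$. Summing over the grid gives

$$\mathbb EZ_k\le e^{CL},\qquad\mathbb P(\mathcal B_1)\le d\,e^{CL}.$$

Choosing indices one at a time shows that $Z_k\ge(X-2rk)_+^k$, so $X^k\le C(1+Z_k)$. Off $\mathcal B_1$ we have $Z_k\le Y(x,\dots,x)$. By Cauchy–Schwarz and (15), for every $k$,

$$
\mathbb EX^k\le C\big(1+\mathbb EY(x,\dots,x)\big)+C\,\mathbb P(\mathcal B_1)^{1/2}(1+\mathbb EZ_{2k})^{1/2}=O(1).\tag{18}
$$

### Step 4: overlapping spacings

This step is needed only for $r\ge2$. Let $\mathcal B_2$ be the event that $i$ and $i+l$ are both $x$-large, for some $i$ and some $1\le l<r$. In that case

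$$(\lambda_{i+r+l}-\lambda_i)+(\lambda_{i+r}-\lambda_{i+l})>2t_r(x).$$

The two terms are an $(r+l)$-spacing and an $(r-l)$-spacing, both starting in $I$.

Now $b_m$ is affine in $m$, while $\gamma_{m+l}+\gamma_{m-l}-2\gamma_m=-\beta l^2/2$. So for any fixed $x'$, (2) gives

$$u_{r+l}(x')+u_{r-l}(x')-2u_r(x)=\frac{-l^2\log\ell+O(1)}\ell,$$

which is negative for large $N$. Hence on $\mathcal B_2$ we have $X_{r+l}(x')+X_{r-l}(x')\ge1$ for some $l$. By (17), $\limsup\mathbb P(\mathcal B_2)\le2re^{-x'}$. Letting $x'\to\infty$ gives $\mathbb P(\mathcal B_2)\to0$.

### Step 5: conclusion

Let $Y^*$ count all tuples of distinct indices in which $i_j$ is $x_j$-large, with no separation condition. Apply Steps 3 and 4 with $x=\min_jx_j$. Off $\mathcal B_1\cup\mathcal B_2$ we have $Y^*=Y$, and both counts are always at most $X^k$. By (15), (18) and Cauchy–Schwarz,

$$\mathbb EY^*\longrightarrow e^{-x_1-\dots-x_k}.$$

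Take differences in the $x_j$. The joint factorial moments of the counts of the $\tau_i$ in disjoint intervals bounded below then converge to those of the Poisson process. The method of moments proves the theorem for $I$.

Finally, let $I$ be the whole circle, and remove an arc of length $2\pi\eta$. Changing $|I|$ in (2) only shifts $x$. So the points from the remaining arc converge to a Poisson process of intensity $(1-\eta)e^{-x}dx$. By (17), the removed arc contributes a point above $x$ with probability at most $\eta e^{-x}+o(1)$. Let $\eta\to0$. ∎

## 6. Proofs of the corollaries

**Corollary 2.** We have $4\ell=\sqrt{(64/\beta)\log N}$, so Theorem 1 gives convergence in probability. Fix $B>1$. The grid argument of Step 3, rotation invariance and Proposition 8(a) give

$$\mathbb P(NM_N>4B\ell)\le N^{1-B^2+o(1)}.$$

Since $M_N\le2\pi$ and $B$ is arbitrary, every moment of $NM_N/(4\ell)$ is bounded. Convergence in every $L^p$ follows. ∎

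**Corollary 3.** For the GOE, the statement is Theorem 1 with $r=1$, $b=-\frac12$, $q=-\frac98$ and $\kappa=2^{7/24}c_0$.

The comparison theorem [LLM, Corollary 2.6], in its version for gaps with $\lambda_i\in I$, states the following. For a real symmetric generalized Wigner matrix $H$ there are $c,C>0$ such that, for smooth $\psi$,

$$
\Big|(\mathbb E_H-\mathbb E_{\rm GOE})\,\psi\big(NT_k/\sqrt{\log N}\big)\Big|\le CN^{-c}\max_{0\le j\le3}\|\psi^{(j)}\|_\infty .
$$

The variable in Corollary 3 is an affine function of $NT_k/\sqrt{\log N}$ with slope $O(\log N)$. For a fixed smooth, compactly supported function of that variable, the two expectations therefore differ by $O(N^{-c}\log^3N)$. So the limit laws agree. ∎

## References

[B] P. Bourgade, *Extreme gaps between eigenvalues of Wigner matrices*, J. Eur. Math. Soc. 24 (2022); arXiv:1812.10376.

[BB] G. Ben Arous and P. Bourgade, *Extreme gaps between eigenvalues of random matrices*, Ann. Probab. 41 (2013); arXiv:1010.1294.

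[BTW] E. Basor, C. Tracy and H. Widom, *Asymptotics of level-spacing distributions for random matrices*, Phys. Rev. Lett. 69 (1992). See also P. Forrester, *Asymptotics of spacing distributions 50 years later*, arXiv:1204.3225.

[C] C. Charlier, *Largest gaps between bulk eigenvalues of unitary-invariant random Hermitian matrices*, arXiv:2602.07524.

[dB] N. G. de Bruijn, *On some multiple integrals involving determinants*, J. Indian Math. Soc. 19 (1955).

[D] M. Dieng, *Distribution functions for edge eigenvalues in orthogonal and symplectic ensembles: Painlevé representations*, Int. Math. Res. Not. (2005).

[E] T. Ehrhardt, *Dyson's constants in the asymptotics of the determinants of Wiener–Hopf–Hankel operators with the sine kernel*, Comm. Math. Phys. 272 (2007); arXiv:math/0605003.

[F] W. H. J. Fuchs, *On the eigenvalues of an integral equation arising in the theory of band-limited signals*, J. Math. Anal. Appl. 9 (1964).

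[FW] R. Feng and D. Wei, *Large gaps of CUE and GUE*, arXiv:1807.02149.

[LLM] B. Landon, P. Lopatto and J. Marcinek, *Comparison theorem for some extremal eigenvalue statistics*, Ann. Probab. 48 (2020); arXiv:1812.10022.

[M] M. L. Mehta, *Random Matrices*, 3rd ed., Elsevier, 2004.

[N] F. Nazarov, *Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type*, Algebra i Analiz 5 (1993). See also P. Jaming, arXiv:math/0612367.

[S] G. Szegő, *Orthogonal Polynomials*, 4th ed., Amer. Math. Soc., 1975.

[TW] C. Tracy and H. Widom, *On orthogonal and symplectic matrix ensembles*, Comm. Math. Phys. 177 (1996).

[V] J. Vinson, *Closest spacing of eigenvalues*, Ph.D. thesis, Princeton, 2001; arXiv:1111.2743.
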